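\documentclass[12pt]{amsart}

\usepackage[margin=1in]{geometry}
\usepackage{amsmath,amssymb,amsthm,mathtools}
\usepackage{enumitem}
\usepackage[hidelinks]{hyperref}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{corollary}[theorem]{Corollary}
\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}
\newtheorem{remark}[theorem]{Remark}
\newtheorem{question}[theorem]{Question}
\numberwithin{equation}{section}

\newcommand{\R}{\mathbb R}
\newcommand{\Z}{\mathbb Z}
\newcommand{\Q}{\mathbb Q}
\newcommand{\cH}{\mathcal H}
\newcommand{\cK}{\mathcal K}
\newcommand{\cN}{\mathcal N}
\newcommand{\cW}{\mathcal W}
\newcommand{\cF}{\mathcal F}
\newcommand{\cR}{\mathcal R}
\newcommand{\cS}{\mathcal S}
\newcommand{\tr}{\operatorname{tr}}
\newcommand{\dv}{\operatorname{div}}
\newcommand{\spt}{\operatorname{spt}}
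\newcommand{\sgn}{\operatorname{sgn}}
\newcommand{\diag}{\operatorname{diag}}
\newcommand{\Sing}{\operatorname{Sing}}
\newcommand{\res}{\mathbin{\llcorner}}
\newcommand{\one}{\mathbf 1}

\title{On Singular Sets of Anisotropic Stationary Hypersurfaces}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
The singular set of a stationary integral $m$-varifold in Euclidean space has Hausdorff dimension at most $m-1$. For points without a flat tangent cone this goes back to Federer and Almgren, and the full statement was recently proved by OpenAI. Both arguments use the monotonicity formula, which is not available for anisotropic energies.

We show that the bound is false for anisotropic energies, even in codimension one. For every sufficiently large $n$, we construct a smooth, even, uniformly elliptic integrand on $\R^n$ and a stationary integral $(n-1)$-varifold whose singular set has Hausdorff dimension greater than $n-2$. In fact, every dimension in an interval $[n-2,n-2+\varepsilon]$ occurs.

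Our varifolds have bounded multiplicity and satisfy two-sided density bounds. They are polyhedral away from a Cantor set, and no blow-up at a point of this set is flat. Thus the classical stratification bound fails as well.
\end{abstract}

\maketitle

\section{Introduction}

Let $n\ge3$. An \emph{elliptic integrand} is an even, positively one-homogeneous function $\Phi:\R^n\to[0,\infty)$, smooth and positive away from the origin, such that $D^2\Phi(\nu)$ is positive definite on $\nu^\perp$ for every $\nu\ne0$. The area integrand is $\Phi(\nu)=|\nu|$.

We identify an integral $(n-1)$-varifold with its weight $V=\theta\,\cH^{n-1}\res M$, where $M$ is rectifiable with unit normal $\nu$ and $\theta$ takes positive integer values. It is \emph{$\Phi$-stationary} if the first variation of $\int\Phi(\nu)\,dV$ vanishes, that is,
\begin{equation}\label{stationary}
 \delta V(\varphi):=\int T(\nu):D\varphi\,dV=0\quad\text{for all }\varphi\in C^1_c(\R^n;\R^n),
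\end{equation}
where
$$
 T(\nu):=\Phi(\nu)I-\nu\otimes D\Phi(\nu).
$$
Here $(a\otimes b)_{ij}=a_ib_j$ and $A:D\varphi=\sum A_{ij}\partial_j\varphi_i$. Define
$$
 \Sing(V):=\{x\in\spt V\mid \spt V\text{ is not a smooth embedded hypersurface near }x\}.
$$
A \emph{blow-up} of $V$ at $x$ is a weak limit of the measures $r^{1-n}V(x+r\,\cdot\,)$ along a sequence $r\to0$. Let $\cS(V)$ be the set of points of $\Sing(V)$ at which no blow-up is supported in a hyperplane.

The sum of two crossing hyperplanes is stationary for every $\Phi$, so both sets can have dimension $n-2$. For the area integrand they cannot be larger.

\begin{theorem}[\cite{Federer,Almgren,OpenAI}]\label{thm-area}
If $\Phi(\nu)=|\nu|$, then every stationary integral $(n-1)$-varifold satisfies
$$\dim_\cH\cS(V)\le n-2\quad\text{and}\quad\dim_\cH\Sing(V)\le n-2.$$
\end{theorem}

The first bound is part of the Federer--Almgren stratification, and Naber--Valtorta \cite{NV} proved that $\cS(V)$ is countably $(n-2)$-rectifiable. The second bound was a well-known conjecture, recorded by Brena--Decio--De Lellis \cite[Conjecture 1.1]{BDD}, and was proved in every codimension in \cite{OpenAI}. The anisotropic form of that conjecture is the following.

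\begin{question}\label{Q-1}
Does Theorem \ref{thm-area} hold for every elliptic integrand?
\end{question}

The known proofs do not extend, because Allard \cite{Allard74} showed that the usual monotonicity formula singles out the linear images of the area integrand. Nevertheless, much of the theory has been recovered without monotonicity. Allard \cite{Allard86} proved integrality and regularity theorems in codimension one under density hypotheses, and De Philippis--De Rosa--Ghiraldin \cite{DDG} proved the rectifiability theorem. Michael--Simon inequalities and Allard-type theorems are now known for various classes of integrands \cite{DP,FT,DFT}. For minimizing boundaries, Schoen--Simon--Almgren \cite{SSA} proved that the singular set is $\cH^{n-3}$-null. We refer to \cite{DeRosa} for a survey, where the lack of a stratification is also discussed.

In the negative direction, Hirsch--Tione \cite{HT} constructed irregular stationary graphs with real multiplicity, in higher codimension and for polyconvex integrands that are not required to be nonnegative. We know of no earlier example violating either bound of Theorem \ref{thm-area} for an elliptic integrand in codimension one.

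\subsection{Singular sets of dimension greater than $n-2$}
We give a negative answer to Question \ref{Q-1}. Both bounds fail, and they fail even for varifolds that satisfy the density bounds which monotonicity would have provided.

\begin{theorem}\label{main-thm}
For every sufficiently large $n$, there exist an elliptic integrand $\Phi$ on $\R^n$ and $\varepsilon>0$ with the following property. For every $s\in(0,n-2+\varepsilon]$, there exist a $\Phi$-stationary integral $(n-1)$-varifold $V$ in $\R^n$ and a Cantor set $K\subset\Sing(V)$ with $\dim_\cH K=s$. Moreover, the following hold.
\begin{enumerate}[label=\textup{(\roman*)}]
\item In $\R^n\setminus K$, the varifold $V$ is a locally finite sum of flat polyhedral faces, with finitely many normal directions in total. Outside $[-1,1]^n$, it is an integer multiple of the sum of the coordinate hyperplanes.
\item The multiplicity of $V$ is bounded, and there is $C>0$ such that
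$$C^{-1}r^{n-1}\le V(B_r(x))\le Cr^{n-1}\quad\text{for all }x\in\spt V\text{ and }0<r\le1.$$
\item $K\subset\cS(V)$.
\end{enumerate}
\end{theorem}

By (i), the set $\Sing(V)\setminus K$ lies in countably many $(n-2)$-planes, and $\cS(V)$ contains an open piece of one of them. This gives the following.

\begin{corollary}
Let $n$, $\Phi$ and $\varepsilon$ be as in Theorem \ref{main-thm}. For every $s\in[n-2,n-2+\varepsilon]$, there is a $\Phi$-stationary integral $(n-1)$-varifold with
$$\dim_\cH\cS(V)=\dim_\cH\Sing(V)=s.$$
\end{corollary}

\begin{remark}
Our integrand is a smooth approximation of the maximum norm, and we do not estimate $\varepsilon$ or the smallest admissible $n$. We do not know whether such examples exist in $\R^3$, or for integrands close to the area. Our varifolds are only claimed to be stationary. The question in \cite{DeRosa} about fractal singular sets of minimizers is not addressed here.
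\end{remark}

\subsection{The construction}
Let $\Pi$ be the sum of the coordinate hyperplanes. We find a signed stationary polyhedral varifold $G$, compactly supported in the cube $(-1,1)^n$, such that $\Pi+G$ is nonnegative and contains $m$ disjoint copies of the part of $\Pi$ in this cube, scaled by a factor $\rho$, with
$$m\rho^{n-2}>1.$$
We then add a rescaled copy of $G$ to each of these copies, and repeat. Adding rescaled, compactly supported profiles to a fixed background is also the technique by which Chu \cite{Chu} prescribes singular sets of fully nonlinear equations. There the profiles have disjoint supports, while here they are nested.

We obtain $G$ from a smooth matrix field. By \eqref{stationary}, a field $\sum g_\nu(x)T(\nu)$ with $g_\nu\ge0$ describes a diffuse stationary varifold exactly when its rows are divergence-free. On a lattice of mesh $h$, we approximate it by faces of multiplicity about $hg_\nu$. If the field has size $1/h$ on a set $\Omega$, this produces about $|\Omega|h^{-n}$ crossings of multiplicity one. So we need $|\Omega|h^{-2}$ to be large, which is the failure of an $L^2$ bound. We also need the field to vary slowly at scale $h$.

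These two requirements are met by two different fields. A laminate in three variables violates the $L^2$ bound, but oscillates too quickly. A homogeneous field in $k$ variables raises the amplitude much faster than it reduces the scale, at a cost in $L^2$ that is negligible for large $k$. The latter is the reason for taking $n$ large. Laminates are a standard tool for disproving integrability estimates; see \cite{MS,Faraco}, and see \cite{Serre,GRS} for divergence-free fields with values in a cone.

Polyhedral surfaces with prescribed distributions of tangent planes were constructed by Burago--Ivanov \cite{BI} and De Rosa--Lei--Young \cite{DLY}. In our setting the approximation must also be exactly stationary. We cancel its error with auxiliary faces, and we choose $D\Phi$ generically at their normals so that they can carry any balanced load. This is a generic rigidity argument in the spirit of \cite{AR}.

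\medskip

Section \ref{sec-fields} constructs the matrix field, and Section \ref{sec-poly} proves the polyhedral approximation result. Theorem \ref{main-thm} is proved in Section \ref{sec-proof}. Appendix \ref{app} contains the rigidity argument. Throughout, a matrix field is called divergence-free if each of its rows is, and $c,C$ denote positive constants that may change from line to line.

\section{Divergence-free fields and the maximum norm}\label{sec-fields}

For $n\ge2$, consider the open convex cone
$$
 \cK_n:=\bigl\{(\tr B)I-B\mid B\in\R^{n\times n},\ |B_{ji}|<B_{ii}\text{ for all }j\ne i\bigr\}.
$$
Its closure is generated by the matrices $T(\nu)$ of the maximum norm. We write $A\succ A'$ if $A-A'\in\cK_n$. Note that $I\succ0$.

\begin{definition}
Let $P\subset\R^n$ be an open parallelepiped, and let $A\succ0$. A \emph{pattern of type $(a,\ell,v)$ on $(P,A)$} consists of a divergence-free field $U\in C_c^\infty(P;\R^{n\times n})$ and disjoint translates $P_1,\dots,P_m$ of $\ell P$, with closures in $P$, such that $m\ell^n\ge v$ and
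$$
 A+U\succ0\ \text{ in }P,\qquad A+U\succ aA\ \text{ on each }\overline{P_j}.
$$
Here $a,v>0$ and $0<\ell<1$.
\end{definition}

The goal of this section is the following.

\begin{proposition}\label{prop-pattern}
For every sufficiently large $n$ and every cube $P\subset\R^n$, there is a pattern on $(P,I)$ whose type satisfies
$$a\ell>1\quad\text{and}\quad va^2>1.$$
\end{proposition}

\begin{remark}
For the area integrand, the corresponding cone is given by positive definite symmetric $B$, and then $va^2\le1$ for every pattern. Indeed, the quadratic form $(\tr B)^2-|B|^2$ is nonnegative and monotone on that cone, and is nonpositive when $(\tr B)I-B$ has a kernel. The inequality follows from Plancherel's theorem.
\end{remark}

We start with three elementary lemmas.

\begin{lemma}\label{lem-compose}
\textup{(a)} Patterns of types $(a,\ell,v)$ and $(a',\ell',v')$ on $(P,A)$ yield a pattern of type $(aa',\ell\ell',vv')$ on $(P,A)$.

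\textup{(b)} Given $(P,A)$ and $(P',A')$, there are $c_1,c_2>0$ such that every pattern of type $(a,\ell,v)$ on $(P,A)$ yields a pattern of type $(c_1^2a,c_2^2\ell,c_2^{2n}v)$ on $(P',A')$.
\end{lemma}

\begin{proof}
For (a), add to $U$ a rescaled copy of $aU'$ in each $P_j$, and write
$$A+U+aU'=(A+U-aA)+a(A+U').$$

For (b), choose $c_1$ with $A'\succ c_1A$ and $A\succ c_1A'$. Choose $c_2$ so that $P'$ contains a translate of $c_2\overline P$ and $P$ contains a translate of $c_2\overline{P'}$. Shrink the pattern by the factor $c_2$, place it in $P'$, and multiply its field by $c_1$. Each shrunken $P_j$ contains a translate of $c_2^2\ell P'$.
\end{proof}

\begin{lemma}\label{lem-cylinder}
Let $1\le k<n$, let $\pi:\R^n\to\R^k$ be linear and surjective, and let $A\succ0$. Suppose that $W\in C_c^\infty((0,1)^k;\R^{n\times n})$ satisfies $\int W=0$ and $A+W\succ0$, and that $W\circ\pi$ is divergence-free.

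\textup{(a)} For every $\eta\in(0,1/4)$, there are linear coordinates $(y,z)$ on $\R^n$, with $y=\pi x$, and a divergence-free field $U$ compactly supported in their open unit cube $P$, such that $U$ is smooth, $A+U\succ0$, and $U=W(y)$ for $z\in[\eta,1-\eta]^{n-k}$.

\textup{(b)} Let $t$ be an integer. Suppose that $A+W\succ aA$ on the closures of $m$ disjoint open cubes of side $1/t$ in $(0,1)^k$, and let $0<v<mt^{-k}$. Then there is a pattern of type $(a,\ell,v)$ on some $(P,A)$, with $\ell\ge1/(2t)$.
\end{lemma}

\begin{proof}
Complete $y$ to linear coordinates $(y,z)$. In these coordinates a row of $W$ is a vector field $u=(u',u'')$ with $\dv_yu'=0$. Since $\int u''=0$, we can write $u''_b=\dv_yw_b$ with $w_b\in C_c^\infty((0,1)^k;\R^k)$. For any function $\chi(z)$, the field
$$\textstyle \chi u-\sum_b(\partial_{z_b}\chi)\,(w_b,0)$$
is divergence-free. Take $\chi=\chi_0(z/L)$, where $\chi_0\in C_c^\infty((0,1)^{n-k};[0,1])$ equals $1$ near $[\eta,1-\eta]^{n-k}$. The matrices $A+\chi W$ lie in a fixed compact subset of $\cK_n$, and the correction is $O(1/L)$. Taking $L$ large and replacing $z$ by $z/L$ gives (a).

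For (b), let $\ell=(1-2\eta)/t$. The cube $[\eta,1-\eta]^{n-k}$ is tiled by $t^{n-k}$ cubes of side $\ell$. We thus obtain $mt^{n-k}$ translates of $\ell P$, which fill the fraction $mt^{-k}(1-2\eta)^n$ of $P$. This exceeds $v$ for small $\eta$.
\end{proof}

\begin{lemma}\label{lem-embed}
Let $2\le d<n$, and let $\mathcal C\subset\cK_d$ be compact. There is $\gamma>0$ such that the linear map $\iota(A):=\diag\bigl(A,\gamma(\tr A)I_{n-d}\bigr)$ sends $\mathcal C$ into $\cK_n$.
\end{lemma}

\begin{proof}
Write $A=\tau I-B$ with $\tau=\tr B$, so that $\tr A=(d-1)\tau$. Let
$$\widetilde B:=\diag\Bigl(B-\eta\tau\tfrac{n-d}{d-1}I_d,\ \eta\tau I_{n-d}\Bigr).$$
Then $(\tr\widetilde B)I-\widetilde B=\diag\bigl(A,(1-\eta\frac{n-1}{d-1})\tau I_{n-d}\bigr)$. For small $\eta>0$, the matrix $\widetilde B$ satisfies the inequalities defining $\cK_n$ for all $A\in\mathcal C$.
\end{proof}

The next lemma violates the $L^2$ bound. It is important that its constants do not depend on $n$.

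\begin{lemma}\label{lem-gain}
Let $a_0=360$ and $v_0=340^{-2}$. There is $\ell_0>0$ such that, for every $n\ge4$, there is a pattern of type $(a_0,\ell,v_0)$ with $\ell\ge\ell_0$ on some $(P,A)$ in $\R^n$.
\end{lemma}

\begin{proof}
For $z=(p,q,r,s)\in\R^4$, let
$$
 L(z):=\begin{pmatrix}r+s&s-r\\q-p&p+q\end{pmatrix}=(\tr B)I-B,
 \qquad B=\begin{pmatrix}p+q&r-s\\p-q&r+s\end{pmatrix}.
$$
Then $L(z)\in\cK_2$ exactly when all entries of $z$ are positive, and
$$\tr L(z)\cdot\det L(z)=2(p+q+r+s)(ps+qr).$$
Call $z$ \emph{null} if this product vanishes. Let $z_0:=(146,10,10,1)$. We have
\begin{equation}\label{splittings}
\begin{aligned}
 (146,10,10,1)&=\tfrac12(125,20,20,2)+\tfrac12(167,0,0,0),\\
 (125,20,20,2)&=\tfrac58(200,32,20,2)+\tfrac38(0,0,20,2),\\
 (200,32,20,2)&=\tfrac1{100}(200,3200,20,200)+\tfrac{99}{100}(200,0,20,0).
\end{aligned}
\end{equation}
In each line, the two vectors on the right differ by a null vector. The involution $\sigma(p,q,r,s):=(q,p,s,r)$ preserves null vectors, and
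$$(200,3200,20,200)=20\sigma z_0+(0,280,0,0).$$

First add $z_0/10$ to every vector in \eqref{splittings}. Next apply $20\sigma$ to \eqref{splittings}, and add $z_0/10+(0,280,0,0)$ to every vector. This gives six consecutive splittings
$$\zeta_{j-1}=\lambda_j\zeta_j+(1-\lambda_j)\zeta_j',\qquad 1\le j\le6,$$
in which all vectors have positive entries and each $\zeta_j-\zeta_j'$ is null. Moreover, $\zeta_0=\frac{11}{10}z_0$, $\zeta_6\ge400z_0$ entrywise, and $\lambda_1\cdots\lambda_6=320^{-2}$. In particular, $\zeta_6-a_0\zeta_0$ has positive entries.

Apply Lemma \ref{lem-embed} with $d=2$ and $n=3$ to the images under $L$ of these finitely many vectors. The matrices $A_j:=\iota L(\zeta_j)$ and $A_j':=\iota L(\zeta_j')$ lie in $\cK_3$, and $A_6\succ a_0A_0$. Since $\det\iota L(z)=\gamma\tr L(z)\det L(z)$, there is $\xi_j\ne0$ with $(A_j-A_j')\xi_j=0$.

Choose $u\in C_c^\infty((0,1))$ with $\int u=0$ and $-\lambda_j\le u\le1-\lambda_j$, such that $u=1-\lambda_j$ on an interval of length close to $\lambda_j$. The field $u(\xi_j\cdot x)(A_j-A_j')$ is divergence-free, and adding it to $A_{j-1}$ gives values on the segment between $A_j'$ and $A_j$. We localize it to a parallelepiped by Lemma \ref{lem-cylinder}(a). Any bounded open set can be filled, up to arbitrarily small measure, by finitely many disjoint homothetic copies of that parallelepiped. Hence, in any such set, a compactly supported divergence-free perturbation changes $A_{j-1}$ into $A_j$ on an open subset of relative measure arbitrarily close to $\lambda_j$, without leaving $\cK_3$.

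After six steps, we obtain a divergence-free $W\in C_c^\infty((0,1)^3;\R^{3\times3})$ such that $A_0+W\succ0$, and $A_0+W=A_6$ on an open set of measure greater than $v_0$. For some integer $t$, this set contains the closures of $m$ disjoint cubes of side $1/t$ with $mt^{-3}>v_0$. Also $\int W=0$, because $W$ is divergence-free and compactly supported.

Finally, let $n\ge4$. Apply Lemma \ref{lem-embed} with $d=3$ to the compact set consisting of $A_6-a_0A_0$ and the values of $A_0+W$. The field $\iota W(x_1,x_2,x_3)$ is divergence-free in $\R^n$. Lemma \ref{lem-cylinder}(b) gives the result, with $\ell_0=1/(2t)$.
\end{proof}

The following lemma increases the product $a\ell$ at a small cost in $va^2$.

\begin{lemma}\label{lem-amplify}
Let $k\ge8$. For every sufficiently large $n$, there are $t>1$ and a pattern of type $(a_1,\ell_1,v_1)$ on some $(P,I)$ in $\R^n$ such that
$$a_1\ell_1\ge t^{k/2-3}\quad\text{and}\quad v_1a_1^2\ge t^{-3}.$$
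\end{lemma}

\begin{proof}
Let $\alpha:=k/2-1$ and $\beta:=\alpha/(k-1-\alpha)=1-2/k$, and fix $\gamma\in(\beta,1)$. For $y\in\R^k\setminus\{0\}$, write $\hat y=y/|y|$. Choose unit vectors $\omega^1,\dots,\omega^J\in\R^k$ whose convex hull contains $\overline{B_\gamma}$ in its interior. By a partition of unity, there are smooth positive functions $\lambda_b$ on $\mathbb S^{k-1}$ with
$$\textstyle\sum_b\lambda_b=1\quad\text{and}\quad\sum_b\lambda_b(\hat y)\,\omega^b=\gamma\hat y.$$
If $n$ is large, we can divide $\{1,\dots,n\}$ into $J$ groups whose sizes $n_b\ge2$ satisfy
\begin{equation}\label{group-size}
 \beta/\gamma+2/(n_b-1)<1.
\end{equation}
For $i$ in the $b$th group, set
$$
 \omega_i:=\omega^b,\qquad\theta_i(y):=|y|^{-\alpha}\lambda_b(\hat y)/n_b,\qquad
 g_i(y):=-(\beta/\gamma)\,\omega_i\cdot\hat y.
$$
Define $\pi x:=\sum x_i\omega_i$, and define $B(y)$ by
$$
 B_{ji}:=\theta_i\cdot
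 \begin{cases}
  1&\text{if }i=j,\\
  g_j-(1-g_j)/(n_b-1)&\text{if $i\ne j$ and both are in the $b$th group},\\
  g_j&\text{otherwise}.
 \end{cases}
$$
By \eqref{group-size}, $H:=(\tr B)I-B$ takes values in $\cK_n$. By homogeneity, $H\succ c|y|^{-\alpha}I$.

We have $\tr B=|y|^{-\alpha}$. The sum of $B_{ji}$ over all $i$ in a group equals the sum of $g_j\theta_i$ over that group, so
$$\textstyle\sum_iB_{ji}\omega_i=g_j\sum_i\theta_i\omega_i=-\beta|y|^{-\alpha}(\omega_j\cdot\hat y)\hat y.$$
Thus the $j$th row $H_j$ of $H$ satisfies $\pi H_j=|y|^{-\alpha}\bigl(\omega_j+\beta(\omega_j\cdot\hat y)\hat y\bigr)$, and
$$
 \dv_y(\pi H_j)=\bigl(-\alpha+\beta(k-1-\alpha)\bigr)|y|^{-\alpha-1}\omega_j\cdot\hat y=0.
$$
Since $\alpha<k-1$, this holds in distributions on all of $\R^k$. Note that $\dv_x(F\circ\pi)=(\dv_y\pi F)\circ\pi$ for every $F:\R^k\to\R^n$.

Let $\chi\in C_c^\infty(B_{1/4};[0,1])$ equal $1$ near $0$. The functions $\dv_y(\chi\,\pi H_j)$ are smooth, have compact support in $B_{1/4}$, and have integral zero. Hence there is $E\in C_c^\infty(B_{1/4};\R^{n\times n})$ such that $W_0:=\chi H+E$ satisfies $\dv_y(\pi W_{0,j})=0$ for every row. It follows that the rows of $\int W_0$ lie in $\ker\pi$. After subtracting from $E$ the product of $\int W_0$ and a bump function of integral one, we may therefore also assume that $\int W_0=0$.

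Let $\phi_t\ge0$ be a mollifier supported in $B_{1/t}$, where $t$ is a large integer, and let $W:=\tau\,W_0*\phi_t$. Here $\tau>0$ is independent of $t$, and is so small that $I+\tau E*\phi_t\succ0$. Then $I+W\succ0$ everywhere, and $I+W\succ ct^\alpha I$ on the closed cube of side $1/t$ centered at $0$, with $c$ independent of $t$. After a translation, Lemma \ref{lem-cylinder}(b) gives a pattern with
$$a_1=ct^{k/2-1},\qquad\ell_1\ge1/(2t),\qquad v_1=t^{-k}/2.$$
Both inequalities hold when $t$ is large.
\end{proof}

\begin{proof}[Proof of Proposition \ref{prop-pattern}]
Let $\vartheta:=v_0a_0^2>1$. Fix $k\ge8$ such that $a_0\ell_0\vartheta^{(k-6)/8}>1$. Then take $n$ and $t$ as in Lemma \ref{lem-amplify}.

For large $N$, let $N'$ be the largest integer with $t^{N'}\le\vartheta^{N/4}$. Compose $N$ copies of the pattern of Lemma \ref{lem-gain}, and compose $N'$ copies of the pattern of Lemma \ref{lem-amplify}. Transfer both results to $(P,I)$ by Lemma \ref{lem-compose}(b), and compose them. With $c$ independent of $N$, the resulting type satisfies
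$$
 va^2\ge c\,\vartheta^Nt^{-3N'}\ge c\,\vartheta^{N/4}
 \quad\text{and}\quad
 a\ell\ge c\bigl(a_0\ell_0\vartheta^{(k-6)/8}\bigr)^N.
$$
Both quantities exceed $1$ for large $N$.
\end{proof}

\section{Approximation by stationary polyhedral varifolds}\label{sec-poly}

For a compact convex $(n-1)$-dimensional polytope $f$, write $[f]:=\cH^{n-1}\res f$. A \emph{signed polyhedral varifold} is a finite sum $G=\sum\theta_f[f]$ with $\theta_f\in\R$. We define $\delta G$ by \eqref{stationary}, and we compare such sums as signed measures. Given a finite set $\cW\subset\Z^n\setminus\{0\}$, we say that $G$ \emph{has mesh $h$} if every face has rational vertices and lies in a hyperplane
\begin{equation}\label{hyperplanes}
 \{w\cdot x=jh\},\qquad w\in\cW,\ j\in\Z.
\end{equation}
Let $Q:=(-1,1)^n$ and $Q_0:=(0,t_0)^n$, where $t_0:=1/(4n+4)$. Set
$$
 \Pi:=\sum_i\cH^{n-1}\res\{x_i=0\},\qquad
 \Gamma_i^h:=\cH^{n-1}\res\{x_i\in h\Z\},\qquad\Gamma^h:=\sum_i\Gamma_i^h.
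$$

\begin{proposition}\label{prop-poly}
Let $\Phi_0$ be an elliptic integrand, invariant under permutations and sign changes of the coordinates, with $\Phi_0(e_1)=1$. Let $\cN$ be a finite set of unit vectors with rational directions, consisting of $e_1,\dots,e_n$ and of vectors with no zero coordinate.

Then there are a finite set $\cW\subset\Z^n\setminus\{0\}$ containing $e_1,\dots,e_n$, and elliptic integrands $\Phi$ arbitrarily close to $\Phi_0$ in $C^\infty(\mathbb S^{n-1})$, such that $D\Phi(e_i)=e_i$ and $D\Phi(w)\in\Q^n$ for all $w\in\cW$. For each of these $\Phi$, there are $c_0,C_0>0$ such that the following hold whenever $1/h$ is a positive even integer.
\begin{enumerate}[label=\textup{(\roman*)}]
\item There is a stationary signed polyhedral varifold $E$ of mesh $h$, supported in $Q$, with
$$\Pi+E\ge c_0h\,\Gamma^h\res Q_0.$$
\item Let $g=(g_\nu)_{\nu\in\cN}$ be smooth and compactly supported. Suppose that $\sum g_\nu T(\nu)$ is divergence-free, and that $g_\nu\ge0$ for $\nu\notin\{e_1,\dots,e_n\}$. Then there is a stationary signed polyhedral varifold $G$ of mesh $h$, supported within distance $C_0h$ of $\spt g$, with
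$$G\ge\sum_i\Bigl(g_{e_i}(x)-C_0h\sup_{B_{C_0h}(x)}|Dg|\Bigr)\Gamma_i^h.$$
\end{enumerate}
\end{proposition}

We first recall the first variation of a face. Let $f$ have unit normal $\nu$, and let $X=D\Phi(\nu)$. The rows of $T(\nu)$ are tangent to $f$, so the divergence theorem gives
\begin{equation}\label{face-variation}
 \delta[f](\varphi)=\sum_R\int_R\varphi\cdot\bigl((X\cdot\nu)\eta_R-(X\cdot\eta_R)\nu\bigr)\,d\cH^{n-2}.
\end{equation}
Here $R$ runs over the $(n-2)$-dimensional faces of $f$, and $\eta_R$ is the outer unit conormal. The vector in parentheses is obtained by projecting $X$ to the plane $R^\perp$ and rotating it by a right angle.

Accordingly, a \emph{load} on a finite set $\cR$ of $(n-2)$-simplices is a distribution
$$\varphi\mapsto\sum_{R\in\cR}F_R\cdot\frac1{|R|}\int_R\varphi\,d\cH^{n-2},\qquad F_R\in R^\perp.$$
Its \emph{resultant} is $\sum F_R$. A \emph{lattice simplex} is a simplex with vertices in $\Z^n$, and $\sigma\circ w$ denotes the entrywise product of two vectors.

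\begin{lemma}\label{lem-rigid}
Let $\cR$ be a nonempty finite set of lattice $(n-2)$-simplices, none of which contains a segment parallel to a coordinate axis. Let $\cN_*$ be a finite set of unit vectors. There are a finite set $\cF$ of lattice $(n-1)$-simplices, with unit normals $\nu_f$, and a nonzero polynomial $p$ on $(\R^n)^{\cF}$, such that the following hold.

\textup{(a)} No coordinate of any $\nu_f$ vanishes. The vectors $\sigma\circ\nu_f$, for $\sigma\in\{\pm1\}^n$ and $f\in\cF$, are pairwise distinct and do not belong to $\cN_*$.

\textup{(b)} If $\Phi$ is an elliptic integrand with $p\bigl((D\Phi(\nu_f))_{f\in\cF}\bigr)\ne0$, then every load on $\cR$ with resultant zero is a linear combination of the distributions $\delta[f]$, $f\in\cF$.
\end{lemma}

This lemma is proved in Appendix \ref{app}. We also need a form of the classical Maxwell--Cremona correspondence.

\begin{lemma}\label{lem-jump}
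Let $Y:\R^n\to\R^n$ be compactly supported and piecewise constant on a finite polyhedral decomposition. Suppose that its jump across each face $f$, in the direction of the unit normal $\nu_f$, is $\theta_fD\Phi(\nu_f)$. Then $\sum\theta_f[f]$ is stationary.
\end{lemma}

\begin{proof}
We have $DY=\sum\theta_fD\Phi(\nu_f)\otimes\nu_f\,[f]$. Hence $\sum\theta_fT(\nu_f)[f]=(\dv Y)I-(DY)^T$, which is divergence-free.
\end{proof}

\begin{proof}[Proof of Proposition \ref{prop-poly}]
The proof has three steps.

\medskip
\noindent\textbf{Step 1. Choice of $\cW$ and $\Phi$.}
For each $\nu\in\cN$, choose linearly independent vectors $\xi_{\nu,1},\dots,\xi_{\nu,n-1}\in\Z^n\cap\nu^\perp$ such that no $e_j$ lies in the span of any $n-2$ of them. A generic choice has this property. Let $M_\nu$ be the parallelepiped that they span, and let $M_{\nu,b}$ be its facet spanned by all of them except $\xi_{\nu,b}$. Triangulate these facets into lattice simplices, and let $\cR'$ be the set of all simplices obtained. Let $\cR$ consist of their translates by $0,e_1,\dots,e_n$.

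Let $\cN'$ be the set of unit vectors obtained from the directions $(1,\dots,1)$ and $(2,1,\dots,1)$ by permutations and sign changes. Apply Lemma \ref{lem-rigid} to $\cR$ and $\cN\cup\cN'$. Let $\cW$ consist of the primitive integer vectors in the directions $\sigma\circ\nu$, where $\sigma\in\{\pm1\}^n$ and $\nu\in\cN\cup\cN'\cup\{\nu_f\}$.

For $w\in\cW\setminus\{\pm e_i\}$, choose $X_w\in\Q^n$ close to $D\Phi_0(w)$ such that $X_{\sigma\circ w}=\sigma\circ X_w$. On the directions in $\cN'$, we also require the choice to commute with permutations. By Lemma \ref{lem-rigid}(a), the vectors attached to the directions $\nu_f$ can be chosen independently of each other, so we may assume that $p$ does not vanish at them. Define
$$
 \Phi(\nu):=\Phi_0(\nu)+\sum_{w\in\cW\setminus\{\pm e_i\}}\zeta\Bigl(\frac{\nu\cdot w}{|\nu||w|}\Bigr)\bigl(X_w-D\Phi_0(w)\bigr)\cdot\nu.
$$
Here $\zeta$ is a fixed cutoff, equal to $1$ near $1$, whose support is so small that each summand vanishes near all other directions in $\cW$. When the $X_w$ are close enough to $D\Phi_0(w)$, the function $\Phi$ is an elliptic integrand close to $\Phi_0$. It is invariant under sign changes, $D\Phi(w)=X_w$, and $D\Phi(e_i)=e_i$.

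\medskip
\noindent\textbf{Step 2. Proof of (i).}
By the symmetry of the $X_w$, the vectors $D\Phi(1,\dots,1)$ and $D\Phi(2,1,\dots,1)$ are multiples of $(1,\dots,1)$ and of some $(\kappa,1,\dots,1)$, respectively. These multiples are positive, and $\kappa>1$. Indeed, $(D\Phi(\nu)-D\Phi(\nu'))\cdot(\nu-\nu')>0$ when $\nu'$ is obtained from $\nu=(2,1,\dots,1)$ by changing the sign of the second coordinate, or by exchanging the first two coordinates.

For $t\in h\Z\cap(0,t_0)$, let $\psi(x_1):=2|x_1|$ for $x_1\le t$ and $\psi(x_1):=t+x_1$ for $x_1\ge t$. Let
$$\textstyle O:=\{\psi(x_1)+\sum_{j\ge2}|x_j|<1/2\}.$$
Define $Y:=0$ outside $O$, and inside $O$ set
$$
 Y:=-\sgn(x)\circ(\kappa,1,\dots,1)\ \text{ for }x_1<t,\qquad Y:=-\sgn(x)\ \text{ for }x_1>t.
$$
Lemma \ref{lem-jump} applies, and gives a stationary $E_{1,t}$ of mesh $h$ supported in $\overline O\subset Q$. Its multiplicity is positive on $\partial O$, equals $\kappa-1$ on $O\cap\{x_1=t\}$, and is at least $-2\kappa$ on the coordinate hyperplanes. Since $Q_0\cap\{x_1=t\}\subset O$, we obtain
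$$E_{1,t}\ge(\kappa-1)\,\cH^{n-1}\res(Q_0\cap\{x_1=t\})-2\kappa\Pi.$$
Define $E_{i,t}$ by exchanging the coordinates $x_1$ and $x_i$. There are at most $n/h$ pairs $(i,t)$, so $E:=\frac h{2\kappa n}\sum_{i,t}E_{i,t}$ satisfies (i) with $c_0=(\kappa-1)/(2\kappa n)$.

\medskip
\noindent\textbf{Step 3. Proof of (ii).}
By scaling, it suffices to treat mesh $1$. Write $U:=\sum g_\nu T(\nu)$ and $\epsilon(x):=\sup_{B_C(x)}|Dg|$, where the radius $C$ may increase from line to line. No constant in this step depends on $g$. Let $\tau_k$ denote translation by $k$, and define
$$G_1:=\sum_{\nu\in\cN}\sum_{k\in\Z^n}g_\nu(k)\,|M_\nu|^{-1}[k+M_\nu].$$
Almost every point of $\{x_i\in\Z\}$ lies in exactly $|M_{e_i}|$ lattice translates of $M_{e_i}$. The terms with non-coordinate normals are nonnegative. Hence
\begin{equation}\label{G1-lower}
 G_1\ge\sum_i(g_{e_i}-C\epsilon)\Gamma_i^1.
\end{equation}

Call a distribution \emph{small} if it has the form $\delta\sum_{k\in\Z^n,\,f\in\cF}c_{k,f}[k+f]$ with $|c_{k,f}|\le C\epsilon(k)$. We show that $\delta G_1$ is small. By \eqref{face-variation},
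$$\textstyle|M_\nu|^{-1}\delta[M_\nu]=\sum_b\bigl(\tau_{\xi_{\nu,b}}\mu_{\nu,b}-\mu_{\nu,b}\bigr),$$
where $\mu_{\nu,b}$ is a load on $\cR'$ carried by $M_{\nu,b}$. Let $F_{\nu,b}$ be its resultant. Testing with linear maps gives
\begin{equation}\label{T-formula}
 \textstyle T(\nu)=\sum_bF_{\nu,b}\otimes\xi_{\nu,b}.
\end{equation}
Since $T(e_j)=I-e_j\otimes e_j$, the vectors $F_{\nu,b}$ span $\R^n$. So there are loads $\omega_1,\dots,\omega_n$ on $\cR'$ with resultants $e_1,\dots,e_n$. By Lemma \ref{lem-rigid}(b), each of the finitely many loads
\begin{equation}\label{balanced}
 \textstyle\mu_{\nu,b}-\sum_i(F_{\nu,b})_i\,\omega_i\quad\text{and}\quad\omega_i-\tau_{e_j}\omega_i
\end{equation}
is a linear combination of the $\delta[f]$, $f\in\cF$. Now
$$\textstyle\delta G_1=\sum_{k,\nu,b}\bigl(g_\nu(k-\xi_{\nu,b})-g_\nu(k)\bigr)\tau_k\mu_{\nu,b}.$$
By the first family in \eqref{balanced}, this differs by a small distribution from
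$$
 \textstyle\sum_{k,i}y_i(k)\,\tau_k\omega_i,\qquad\text{where }\
 y(k):=\sum_{\nu,b}\bigl(g_\nu(k-\xi_{\nu,b})-g_\nu(k)\bigr)F_{\nu,b}.
$$

Write $\nabla_j\phi(k):=\phi(k+e_j)-\phi(k)$. Telescoping along a fixed lattice path gives $g_\nu(k)-g_\nu(k-\xi)=\sum_j\nabla_j\phi_j(k)$. Here $\phi_j(k)$ is a finite sum of terms $\pm g_\nu(k+k')$, whose signs add up to the $j$th coordinate of $\xi$. By \eqref{T-formula}, it follows that
$$\textstyle y=-\sum_j\nabla_jb_j,\qquad|b_j(k)-U(k)e_j|\le C\epsilon(k).$$
Let $\bar b_j(k)$ be the integral of $Ue_j$ over the facet $\{x_j=k_j\}$ of the cube $k+[0,1]^n$. Since $U$ is divergence-free, $\sum_j\nabla_j\bar b_j=0$. Thus $y=\sum_j\nabla_jd_j$, where $d_j:=\bar b_j-b_j$ satisfies $|d_j|\le C\epsilon$. Summation by parts gives
$$\textstyle\sum_{k,i}y_i(k)\,\tau_k\omega_i=\sum_{k,i,j}\bigl(d_j(k+e_j)\bigr)_i\,\tau_k(\omega_i-\tau_{e_j}\omega_i).$$
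This is small, by the second family in \eqref{balanced}. Hence $\delta G_1=\delta\sum c_{k,f}[k+f]$ with $|c_{k,f}|\le C\epsilon(k)$.

It remains to make the multiplicities of the auxiliary faces nonnegative. Fix $f\in\cF$, and let $w\in\cW$ have the direction of $\nu_f$. Choose $z\in\Z^n$ such that $f-z$ lies in the open orthant containing $w$. Then $f$ lies on the boundary of a cross-polytope
$$\textstyle O=\{\sum_i|w_i||x_i-z_i|<j\},\qquad j\in\Z.$$
Let $Y:=-\sgn(x-z)\circ D\Phi(|w_1|,\dots,|w_n|)$ in $O$, and $Y:=0$ outside. Since $\Phi$ is invariant under sign changes, Lemma \ref{lem-jump} applies. It gives a stationary $G_f$ of mesh $1$, with multiplicity $1$ on $\partial O$, whose other faces lie in the hyperplanes $\{x_i=z_i\}$. Therefore $G_f\ge[f]-C\,\Gamma^1\res B_C$. The varifold
$$\textstyle G:=G_1-\sum c_{k,f}[k+f]+\sum|c_{k,f}|\,\tau_kG_f$$
is stationary, is supported within distance $C$ of $\spt g$, and satisfies $G\ge G_1-C\epsilon\,\Gamma^1$. Together with \eqref{G1-lower}, this proves (ii).
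\end{proof}

\section{Proof of Theorem \ref{main-thm}}\label{sec-proof}

Let $n$ be as in Proposition \ref{prop-pattern}. In Step 1 we choose $\Phi$. In Step 2 we construct the building block $G$, and in Step 3 we iterate it to obtain $V$. Step 4 verifies (i)--(iii).

\medskip
\noindent\textbf{Step 1. Construction of the integrand $\Phi$.}
Let $P:=Q_0$ and $A:=(n-1)I$. Multiplying the field of Proposition \ref{prop-pattern} by $n-1$, we obtain a pattern $U,P_1,P_2,\dots$ on $(P,A)$ with $a\ell>1$ and $va^2>1$. Let $\Omega_1:=\bigcup P_j$. For some $\delta_0\in(0,1)$, the compact set
$$
 \mathcal C:=\{A+U(x)-\delta_0A\mid x\in\overline P\}\cup\{A+U(x)-(a+\delta_0)A\mid x\in\overline{\Omega_1}\}
$$
is contained in $\cK_n$.

Let $\lambda\in(0,1)$ be rational. Consider the vectors $w$ with one coordinate $w_i=1$ and all other coordinates equal to $\pm\lambda$. The corresponding matrices $I-w\otimes e_i$ generate the cone of all $(\tr B)I-B$ with $|B_{ji}|\le\lambda B_{ii}$ for $j\ne i$. We fix $\lambda$ so close to $1$ that $\mathcal C$ lies in the interior of this cone. This property persists under small perturbations of the generators.

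Let $\cN$ consist of $e_1,\dots,e_n$ and the unit vectors in these directions $w$. For a large even integer $q$, let
$$\Phi_0(\nu):=(1-1/q)\|\nu\|_{\ell^q}+|\nu|/q.$$
As $q\to\infty$, we have $\Phi_0(w)\to1$ and $D\Phi_0(w)\to e_i$. So we can fix $q$, and then $\Phi$ and $\cW$ as in Proposition \ref{prop-poly}, such that $\mathcal C$ lies in the interior of the cone generated by $\{T(\nu)\mid\nu\in\cN\}$. Note that $\sum_iT(e_i)=A$.

\medskip
\noindent\textbf{Claim 1.}
There is $g=(g_\nu)_{\nu\in\cN}\in C_c^\infty(P;\R^{\cN})$ such that $\sum g_\nu T(\nu)=U$, $g_\nu\ge0$ for $\nu\notin\{e_1,\dots,e_n\}$, and
$$1+g_{e_i}\ge\delta_0+a\one_{\Omega_1}\quad\text{in }P\text{ for every }i.$$

\begin{proof}[Proof of Claim 1]
The conditions are convex, so by a partition of unity it suffices to satisfy them locally, with $g=0$ on $P\setminus\spt U$. This choice is allowed there, because $a>1$ forces $\overline{\Omega_1}\subset\spt U$.

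Let $x_0\in\spt U$. Put $b:=a+\delta_0$ if $x_0\in\overline{\Omega_1}$, and $b:=\delta_0$ otherwise. Since $A+U(x_0)-bA$ is an interior point of the cone, we can write $A+U-bA=\sum c_\nu T(\nu)$ near $x_0$ with smooth positive functions $c_\nu$. Take $g_{e_i}:=c_{e_i}+b-1$, and $g_\nu:=c_\nu$ for the other $\nu$.
\end{proof}

\noindent\textbf{Step 2. Construction of the building block $G$.}
Let $\Omega_0:=P$, and let $\Omega_j$ be the union of the cubes in the $j$-fold composition of the pattern with itself. These cubes are translates of $\ell^jP$, and $|\Omega_j|\ge v^j|P|$. Let $g^{(j)}$ be the sum of the rescaled copies of $g$ in the cubes of $\Omega_j$. For a large integer $J$, set
$$\textstyle\hat g:=\sum_{j<J}a^jg^{(j)}.$$
The field $\sum\hat g_\nu T(\nu)$ is divergence-free. By Claim 1,
\begin{equation}\label{telescoping}
\begin{aligned}
 \one_P+\hat g_{e_i}
 &=\sum_{j<J}a^j\bigl(\one_{\Omega_j}+g^{(j)}_{e_i}-a\one_{\Omega_{j+1}}\bigr)+a^J\one_{\Omega_J}\\
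 &\ge\delta_0\sum_{j<J}a^j\one_{\Omega_j}+a^J\one_{\Omega_J}.
\end{aligned}
\end{equation}

Let $1/h$ be the largest even integer not exceeding $c_0a^J$. Since $a\ell>1$, we have $h\ell^{-J}\to0$ as $J\to\infty$. The support of $g^{(j)}$ has distance at least $c\ell^j$ from the complement of $\Omega_j$, and $|Dg^{(j)}|\le C\ell^{-j}$. Hence, for large $J$,
\begin{equation}\label{error}
 C_0h\sup_{B_{C_0h}(x)}|D\hat g|\le Ch\ell^{-J}\sum_{j<J}a^j\one_{\Omega_j}(x)\le\delta_0\sum_{j<J}a^j\one_{\Omega_j}(x).
\end{equation}
Apply Proposition \ref{prop-poly}(ii) to $\hat g$. By \eqref{telescoping} and \eqref{error}, we obtain a stationary $\widehat G$, supported in $P$, with
$$\Gamma^h\res P+\widehat G\ge a^J\,\Gamma^h\res\Omega_J.$$
Let $E$ be given by Proposition \ref{prop-poly}(i), and let $G:=E+c_0h\widehat G$. Then $G$ is stationary, has mesh $h$, and is supported in $Q$. Since $c_0ha^J\ge1$,
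\begin{equation}\label{G-lower}
 \Pi+G\ge\Gamma^h\res\Omega_J.
\end{equation}

Let $Z:=\bigcup_{w\in\cW}w^\perp$. Let $z_1,\dots,z_m$ be the points $z\in h\Z^n\setminus Z$ with $z+h\overline Q\subset\Omega_J$. Since $h\ell^{-J}\to0$, we have $m\ge\frac12|\Omega_J|h^{-n}$ for large $J$. Fix a rational $\eta\in(0,1/4)$, independent of $J$, such that $\eta\|w\|_{\ell^1}<1$ for all $w\in\cW$, and put $\rho_0:=\eta h$. The cubes $z_j+\rho_0\overline Q$ are pairwise disjoint, and
\begin{equation}\label{through-center}
 \text{every hyperplane \eqref{hyperplanes} that meets $z_j+\rho_0\overline Q$ contains $z_j$.}
\end{equation}
Moreover,
$$m(\rho_0/2)^{n-2}\ge c\,v^Jh^{-2}\ge c\,(va^2)^J.$$
We now fix $J$ so large that the left side exceeds $1$. By \eqref{G-lower},
\begin{equation}\label{block}
 \textstyle\Pi+G\ge\sum_j\Gamma^h\res(z_j+\rho_0Q).
\end{equation}

\medskip
\noindent\textbf{Claim 2.}
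We may assume that the multiplicities of $G$ are rational.

\begin{proof}[Proof of Claim 2]
Choose a finite arrangement of rational hyperplanes that contains all the faces and cube facets appearing in \eqref{block}, and such that each face of $G$ is a union of its cells. Regard the multiplicities $\theta_f$ of the $(n-1)$-cells contained in faces of $G$ as unknowns.

Condition \eqref{block} is a finite system of linear inequalities with rational coefficients. By \eqref{face-variation}, stationarity means that, for every $(n-2)$-cell $R$, the vector $\sum_{f\supset R}\pm\theta_fD\Phi(\nu_f)$ is parallel to $R$, with signs determined by the orientations. Since $D\Phi(w)\in\Q^n$ for $w\in\cW$, these are linear equations with rational coefficients. The solution set is thus a nonempty rational polyhedron, and so contains a rational point.
\end{proof}

Fix a positive integer $N$ such that $NG$ has integer multiplicities.

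\medskip
\noindent\textbf{Step 3. Construction of the varifold $V$.}
Choose $\varepsilon\in(0,1/2]$ with $m(\rho_0/2)^{n-2+\varepsilon}\ge1$. Given $s\in(0,n-2+\varepsilon]$, let $\rho:=m^{-1/s}$. Then
$$\rho\le\rho_0/2\quad\text{and}\quad m\rho^{n-1}<1.$$
Let $S_j(x):=z_j+\rho x$. For a word $\omega=(j_1,\dots,j_L)$, write $|\omega|=L$ and $S_\omega:=S_{j_1}\circ\cdots\circ S_{j_L}$. The empty word corresponds to the identity. Define
$$\textstyle K_L:=\bigcup_{|\omega|=L}S_\omega\overline Q\quad\text{and}\quad K:=\bigcap_LK_L.$$
The cubes $S_j\overline Q\subset Q$ are pairwise disjoint, so $K$ is a Cantor set of Hausdorff dimension $s$; see \cite{Hutchinson}.

We let $S_\omega$ act on varifolds by moving the faces and keeping their multiplicities. This action preserves stationarity. Write $\Pi_Q:=\Pi\res Q$. By \eqref{block},
$$\textstyle\Sigma:=\Pi_Q+G-\sum_jS_j\Pi_Q\ge0.$$
Define
$$\textstyle V:=N\bigl(\Pi-\Pi_Q+\sum_\omega S_\omega\Sigma\bigr).$$
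The series has finite mass because $m\rho^{n-1}<1$, so $V$ is an integral varifold. For every $L$, the varifold
$$
 \Pi+\sum_{|\omega|<L}S_\omega G
 =\Pi-\Pi_Q+\sum_{|\omega|<L}S_\omega\Sigma+\sum_{|\omega|=L}S_\omega\Pi_Q
$$
is stationary. It differs from $V/N$ by a signed varifold of total mass at most $C(m\rho^{n-1})^L$. Letting $L\to\infty$ gives $\delta V=0$.

\medskip
\noindent\textbf{Step 4. Completion of the proof.}
Since $\spt S_\omega\Sigma\subset K_{|\omega|}$, the sum defining $V$ is locally finite outside $K$. All faces have normal directions in $\cW$. This proves (i).

By \eqref{through-center}, we have $\spt\Sigma\cap S_j\overline Q\subset S_jZ$. Since $z_i\notin Z$, \eqref{through-center} also gives $S_i\overline Q\cap Z=\varnothing$. Hence $\spt\Sigma\cap K_2=\varnothing$. By scaling, and by the separation of the cubes of a given generation, there is $d>0$ such that
\begin{equation}\label{separation}
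 \operatorname{dist}\bigl(\spt S_\omega\Sigma,\,K_{|\omega|+2}\bigr)\ge d\rho^{|\omega|}\quad\text{for every }\omega.
\end{equation}
Thus each point lies in the supports of at most two of the $S_\omega\Sigma$, and the multiplicity of $V$ is bounded.

Let $x\in\spt V$ and $0<r\le1$, and let $L$ be the smallest integer with $2\sqrt n\,\rho^L<r$. Then $\rho^L$ is comparable to $r$, and $B_r(x)$ meets at most $C$ cubes of each generation $j\le L$. The words with $|\omega|\ge L$ therefore contribute at most $Cr^{n-1}$ to $V(B_r(x))$. The same is true of $\Pi-\Pi_Q$, and of the words of any single length $j<L$.

Let $j<L$ be the smallest length that contributes, if there is one. If some length $j'\ge j+2$ also contributes, then \eqref{separation} gives $d\rho^j\le2r$, and so $L-j\le C$. In either case, at most $C$ lengths below $L$ contribute. This proves the upper bound in (ii).

If $x\in K_L$, then $B_r(x)$ contains a cube $S_\omega\overline Q$ with $|\omega|=L$, whose mass is at least $cr^{n-1}$. Otherwise, $x$ lies in the support of $\Pi-\Pi_Q$, or on a face of $S_\omega\Sigma$ with $|\omega|<L$. Such a face is one of finitely many polytopes, scaled by a factor at least $cr$. In each case $V(B_r(x))\ge cr^{n-1}$, and (ii) follows.

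Finally, since $\rho\le\rho_0/2$, inequality \eqref{block} shows that $\Sigma\ge\Gamma^h$ in the ball of radius $\rho_0/8$ centered at $z_1+\frac34\rho_0e_3$. So $\Sigma$ dominates the sum of two concentric $(n-1)$-dimensional disks with normals $e_1$ and $e_2$. Let $x\in K$. By the preceding paragraph, for every $r\le1$, the varifold $V$ dominates two such disks of radius $cr$ contained in $B_r(x)$.

Blow-ups at $x$ exist by (ii), and each of them dominates two orthogonal disks. Hence none is supported in a hyperplane. In particular, $\spt V$ is not a smooth hypersurface near $x$, and $x\in\cS(V)$. This proves (iii) and completes the proof of Theorem \ref{main-thm}. \qed

\appendix

\section{Proof of Lemma \ref{lem-rigid}}\label{app}

\noindent\textbf{Step 1. A coloring.}
We use a simple random argument, of the kind familiar from the study of random complexes \cite{MW}. There is $N_0\ge n+1$ such that, for every set of $N\ge N_0$ points, the $n$-element subsets can be colored with the colors $1,\dots,n$ so that the following holds.
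\begin{quote}
For every $n$-element subset $f$ and every color $i$, there is a point $y\notin f$ such that the other $n$-element subsets of $f\cup\{y\}$ all have color $i$.
\end{quote}
Indeed, color the subsets independently and uniformly. For given $f$ and $i$, the events corresponding to different $y$ are independent, and each has probability $n^{-n}$. So the property fails with probability at most $n\binom Nn(1-n^{-n})^{N-n}$, which tends to zero.

\medskip
\noindent\textbf{Step 2. Choice of $\cF$ and proof of (a).}
For each $R\in\cR$, introduce $N_0$ auxiliary points. Let $\mathcal V_R$ consist of these points and the vertices of $R$, and let $\mathcal V_*$ consist of all auxiliary points. We call these sets \emph{clusters}. Let $\cF$ be the set of simplices spanned by $n$ points of one cluster. Every $f\in\cF$ has at least one auxiliary vertex.

We want (a) to hold, and we want any $n+1$ points of a cluster to be affinely independent. Each of these finitely many requirements holds outside a real algebraic set of positions of the auxiliary points. Since $\Z$ is infinite, it suffices to check that each can be met separately by real points. This is clear for affine independence. Moving an auxiliary vertex changes the normal of a simplex, so any prescribed direction can be avoided.

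By hypothesis, each $R\in\cR$ lies in a hyperplane $H_R$ whose normal has no zero coordinate. Placing the auxiliary points of $\mathcal V_R$ generically in $H_R$ gives all simplices of this cluster that normal. Thus their normals can have nonzero coordinates, and the same is obvious for $\mathcal V_*$.

Now let $f\ne f'$ and $\sigma\in\{\pm1\}^n$. We must arrange that $\nu_f$ is not parallel to $\sigma\circ\nu_{f'}$. If one simplex has an auxiliary vertex that the other lacks, we move that vertex. Otherwise they have the same auxiliary vertices and belong to the same $\mathcal V_R$. If $\sigma=\pm(1,\dots,1)$, the requirement follows from affine independence, since $f$ and $f'$ share a vertex. For any other $\sigma$, it holds when the auxiliary points lie generically in $H_R$. This proves (a).

\medskip
\noindent\textbf{Step 3. Proof of (b).}
Let $\mathcal L:=\bigoplus_RR^\perp$, where $R$ now runs over all $(n-2)$-faces of simplices in $\cF$. These include the members of $\cR$. For $X\in\R^n$, let $\mu_{f,X}\in\mathcal L$ have the components
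$$|R|\bigl((X\cdot\nu_f)\eta_R-(X\cdot\eta_R)\nu_f\bigr)$$
on the faces $R$ of $f$, and zero elsewhere. By \eqref{face-variation}, it represents $\delta[f]$ when $X=D\Phi(\nu_f)$.

Call $u=(u_R)\in\mathcal L$ a \emph{translation} if all $u_R$ are the projections of a single vector. The translations form the orthogonal complement of the elements with resultant zero. So it suffices to find $p$ such that, if $p((X_f))\ne0$, then every $u$ orthogonal to all $\mu_{f,X_f}$ is a translation. We have
$$
 \langle u,\mu_{f,X}\rangle=X\cdot\Theta(f),\qquad
 \Theta(f):=\sum_{R\subset f}|R|\bigl((u_R\cdot\eta_R)\nu_f-(u_R\cdot\nu_f)\eta_R\bigr).
$$

For an oriented $R$, let $J_R$ be the rotation of $R^\perp$ by a right angle such that $J_R\eta=\nu$ whenever $\nu,\eta$, followed by an oriented orthonormal basis of $R$, form a positive orthonormal basis of $\R^n$. Orient $f$ by $\nu_f$. Then $\Theta$ is the simplicial coboundary of the cochain $R\mapsto|R|J_Ru_R$. In particular, it is an $\R^n$-valued cocycle: the signed sum of its values over the facets of any $n$-simplex in a cluster is zero.

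Fix a cluster, and consider the linear map $\Theta\mapsto(X_f\cdot\Theta(f))_f$ on all $\R^n$-valued cocycles of this cluster. Color its simplices as in Step 1, and take $X_f=e_i$ when $f$ has color $i$. For this choice the map is injective. Indeed, if $\Theta$ is in the kernel, then its $i$th component vanishes on the simplices of color $i$, and hence on all simplices by the cocycle identity. Therefore some maximal minor of the map is a nonzero polynomial in $(X_f)$. Let $p$ be the product of these polynomials over all clusters.

Suppose that $p((X_f))\ne0$ and that $u$ is orthogonal to all $\mu_{f,X_f}$. Then $\Theta(f)=0$ for every $f$, that is,
$$\textstyle\sum_{R\subset f}|R|(u_R\cdot\nu_f)\eta_R=0\quad\text{and}\quad\sum_{R\subset f}|R|\,u_R\cdot\eta_R=0.$$
Up to a factor, the only linear relation among the conormals of $f$ is $\sum|R|\eta_R=0$. The first identity therefore says that $u_R\cdot\nu_f$ does not depend on $R$. The second says that the numbers $u_R\cdot\eta_R$ are the inner products of the $\eta_R$ with a single vector tangent to $f$. Hence there is a unique $v_f\in\R^n$ whose projection to $R^\perp$ is $u_R$ for every face $R$ of $f$.

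Let $f_0,\dots,f_n$ be the facets of an $n$-simplex in a cluster. The normal $\nu_{f_i}$ is orthogonal to the common face of $f_i$ and $f_j$, so
$$\nu_{f_i}\cdot v_{f_j}=\nu_{f_i}\cdot v_{f_i}\quad\text{for all }i,j.$$
Since these normals span $\R^n$, all the $v_{f_j}$ coincide. It follows that $v_f$ is constant on each cluster. Every $\mathcal V_R$ shares a simplex with $\mathcal V_*$, so $v_f$ is the same for all $f\in\cF$. Thus $u$ is a translation, and the lemma is proved. \qed

\end{document}
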